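\documentclass[11pt]{article}
\usepackage[hmargin=2.2cm,vmargin=2cm,a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{deff}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\Pgw}{\mathbb P^{\rm GW}}
\newcommand{\Egw}{\mathbb E^{\rm GW}}
\newcommand{\Pg}{\mathbb P^{\rm G}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Positivity of the critical level for the Gaussian free field\\
on all Galton--Watson trees and all graphs with bounded weights}
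\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Drewitz, Gallo and Pr\'evost showed that the critical parameter $h_*$ for level set percolation of the Gaussian free field is positive on supercritical Galton--Watson trees whose conductances have finite mean. We prove this with no assumption on the conductances or on the offspring law beyond supercriticality, and determine when $h_*$ is finite. We also show that there is no percolation at $h_*$, and that at every level below $h_*$ the level set has a transient component, even after a small noise is applied. This answers two questions of those authors. We then leave the setting of trees and prove that $h_*\ge(200\Lambda)^{-1/2}$ on every transient graph in which the total conductance at each vertex is at most $\Lambda$. In particular, the sign clusters percolate on every transient graph of bounded degree with unit conductances.
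\end{abstract}

\section{Introduction}

This article concerns percolation of the level sets of the discrete Gaussian free field. On every transient graph the critical level $h_*$ is non-negative, by an argument of Bricmont, Lebowitz and Maes \cite{BLM}; see \cite[Appendix]{AS}. The strict inequality $h_*>0$ implies that infinite clusters of both signs coexist, and it has been obtained one class of graphs at a time: for $\Z^d$ in high dimension \cite{RS}, for $\Z^d$ with $d\ge3$ \cite{DPR1}, for graphs with regular polynomial volume growth and Green function decay under a further geometric condition \cite{DPR2}, and for regular trees \cite{Sz}. For Galton--Watson trees with offspring mean $m$, it was proved by Ab\"acherli and Sznitman \cite{AS} when $m>2$. Drewitz, Gallo and Pr\'evost \cite{DGP} reached all $m>1$, and allowed random conductances of finite mean.

Our first goal is to remove this last assumption, and to extend the results of \cite{DGP} on noise stability and transience of level sets from small levels to the whole supercritical phase. Our second goal is to show that when the weights are bounded, $h_*>0$ requires no geometric assumption other than transience.

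Both parts rest on one observation. Conditioning a point to be connected to a distant set cannot push the field at that point up by much more than its standard deviation, however unlikely the connection is. We use neither random interlacements nor multi-scale renormalization.

\subsection{Main results}

A \emph{weighted graph} $G$ is a connected, locally finite graph with conductances $\lambda_{x,y}\in(0,\infty)$ on its edges, and we set $\lambda_x=\sum_{y\sim x}\lambda_{x,y}$. If $G$ is transient, the Gaussian free field $\varphi$, with law $\Pg_G$, is the centered Gaussian field whose covariance is the Green function $g^G$, see Section~\ref{sec:gff}. Let
\begin{equation}
E^{\ge h}=\{x:\varphi_x\ge h\},\qquad
h_*(G)=\inf\{h\in\R:\ \Pg_G\text{-a.s.\ }E^{\ge h}\text{ has no infinite component}\}.
\end{equation}
Our random trees are those of \cite{DGP}, without the moment condition. Let $\nu$ be the law of a vector $(\lambda_1,\dots,\lambda_N)$ of positive numbers, of random finite length $N\ge0$. Each vertex of the tree $\T$ receives an independent copy of this vector, which gives its number of children and the conductances of the edges to them. We assume only that
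\begin{equation}\label{eq:super}
m:=\mathbb E^\nu[N]\in(1,\infty].
\end{equation}
We write $\Pgw$ for the law of $\T$ conditioned on survival, $\emptyset$ for the root, and $N$ also for the number of children of the root. The tree is $\Pgw$-a.s.\ transient. In the next two theorems, ``almost surely'' refers to the tree, the field and the noise together.

\begin{thm}\label{thm:gw}
Under \eqref{eq:super}, $h_*(\T)$ is $\Pgw$-a.s.\ equal to a constant $h_*>0$, and for each $h<h_*$ the set $E^{\ge h}$ almost surely has an infinite component. Moreover, $h_*<\infty$ if and only if
\begin{equation}\label{eq:finite}
\Egw\big[N\exp\big(-t/g^{\T}(\emptyset,\emptyset)\big)\big]<\infty\quad\text{for some }t>0.
\end{equation}
\end{thm}

In \cite{DGP}, positivity is proved when $\mathbb E^\nu[\sum_i\lambda_i]<\infty$ or $m>2$, and the remaining case is posed as a question below Theorem~1.1 there. That paper also gives an example with $h_*=\infty$. Note that \eqref{eq:finite} holds whenever $m<\infty$.

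Let $B_p$ be a random set containing each vertex with probability $p$, independently of the other vertices and of the field.

\begin{thm}\label{thm:phase}
Assume \eqref{eq:super}.
\begin{itemize}
\item[(i)] If $h_*<\infty$, then almost surely $E^{\ge h_*}$ has no infinite component.
\item[(ii)] For every $h<h_*$ there is $p<1$ such that $E^{\ge h}\cap B_p$ almost surely has a component which is transient, both for the conductances $\lambda$ and for unit conductances.
\end{itemize}
\end{thm}

Part (ii) answers the question in the remark closing \cite[Section~5]{DGP}. There, percolation of $E^{\ge h}\cap B_p$ is obtained for some small $h>0$, and transience requires in addition i.i.d.\ conductances bounded away from $0$ and $\infty$. On regular trees, where a spectral description of $h_*$ is available \cite{Sz,AC}, part (i) is due to \v Cern\'y and Locher \cite{CL}, and the random walk on supercritical clusters is studied in \cite{CK}. For a different model, the cable loop soup, M\"onch \cite{Mo} recently found the threshold on Galton--Watson trees with unit conductances, also without moment assumptions.

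Our last result holds on general graphs.

\begin{thm}\label{thm:graph}
Let $G$ be a transient weighted graph with $\lambda_x\le\Lambda<\infty$ for all $x$, and let $\delta_\Lambda=(200\Lambda)^{-1/2}$. For every vertex $o$ and every $h\in[0,\delta_\Lambda)$,
\begin{equation}\label{eq:theta}
\Pg_G\big(o\text{ lies in an infinite component of }E^{\ge h}\big)\ \ge\ \Pg_G\big(|\varphi_o|<\delta_\Lambda-h\big),
\end{equation}
and $E^{\ge h}$ almost surely has an infinite component. In particular, $h_*(G)\ge\delta_\Lambda>0$.
\end{thm}

The bound on the weights cannot be dropped, since there is a transient tree with unit conductances and $h_*=0$, see \cite[Remark~2.4]{AS}. The order $\Lambda^{-1/2}$ is optimal by scaling. We have not optimized the constant.

Theorem~\ref{thm:graph} applies to all transient Cayley graphs. It gives $h_*\ge1/(20\sqrt d)$ on every transient subgraph of $\Z^d$ with unit conductances. For $\Z^d$ itself this is a short and quantitative proof of the positivity shown in \cite{DPR1}. For the infinite cluster of supercritical Bernoulli percolation in $d\ge3$, it makes strict the first inequality in the result $0\le h_*<\infty$ of Chiarini, Liu and Nitzschner \cite{CLN}.

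\subsection{Outline of the proof}

On a Galton--Watson tree, the difficulty is that the law of the field near the root depends on the entire tree. We call a vertex a \emph{gate} if the branches through its siblings have conductance to infinity bounded below. Side branches are used in a similar way in \cite{DGP}, and cutsets of vertices with bounded resistance in \cite{AS}. The observation above shows that the probability of reaching a gate changes only by a bounded factor when the subtree below it is replaced by another one of bounded conductance. This leads to a finite-size criterion: if the cluster of the root reaches enough $n$-th gates on average, then percolation occurs, and it persists under a small noise and a small increase of the level. We verify the criterion at every level $h\ge0$ at which there is percolation. We also verify it at $h=0$, using a flow which gains mass near each gate.

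For Theorem~\ref{thm:graph} we start from the field on the cable system of Lupu \cite{Lu}, which percolates above any negative level. We visit the vertices one at a time. At each of them we raise the required level at the vertex and lower it on the adjacent half-edges, and we show that the connection probability does not decrease. Trading room on the cables for height at the vertices is an idea of \cite{DPR1}, and the local comparison is in the spirit of Aizenman and Grimmett \cite{AG}; see also \cite{CDL} for an enhancement of the cable sign clusters. The exchange would be unfavorable if the field next to a pivotal vertex were typically large. We exclude this with the exploration martingale of \cite{LW,DW}.

Section~\ref{sec:not} fixes notation. Section~\ref{sec:warm} proves the basic estimate on trees, and Section~\ref{sec:crit} the finite-size criterion. Theorems~\ref{thm:gw} and \ref{thm:phase} are proved in Sections~\ref{sec:perc} and \ref{sec:trans}. Section~\ref{sec:graph} proves Theorem~\ref{thm:graph} and is independent of Sections~\ref{sec:warm}--\ref{sec:trans}. The appendix contains the zero--one laws.

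\section{Notation and definitions}\label{sec:not}

\subsection{Galton--Watson trees}

We use Ulam--Harris labels, so that the children of $x$ are $x1,x2,\dots$. In a rooted weighted tree $T$, we write $|x|$ for the generation of $x$, $x^-$ for its parent, $T_x$ for the subtree rooted at $x$, and $[\emptyset,x]$ for the path from the root to $x$, or $(\emptyset,x]$ if the root is omitted. Let $\lambda_{x,+}=\sum_{y^-=x}\lambda_{x,y}$. Let $C_x\in[0,\lambda_{x,+}]$ be the effective conductance from $x$ to infinity in $T_x$, which is zero if $T_x$ is finite or recurrent. For $x\ne\emptyset$ put
\begin{equation}
\kappa_x=\lambda_{x^-,x},\qquad \alpha_x=\frac{\kappa_x}{\kappa_x+C_x},\qquad \sigma_x^2=\frac1{\kappa_x+C_x},\qquad \widehat C_x=\alpha_xC_x,\qquad S_x=\sum_{y^-=x^-,\ y\ne x}\widehat C_y .
\end{equation}
The series and parallel laws give $C_x=\sum_{y^-=x}\widehat C_y$, and so $C_{x^-}=S_x+\widehat C_x$.

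We denote by $\bP$ the \emph{unconditioned} law of $\T$, by $f$ the generating function of $N$, and by $q<1$ the extinction probability. Recall that $f'(q)<1$. Let $\mathcal G_x$ be generated by the conductance vectors of all labels other than $x$ and its descendants. For $x\ne\emptyset$, the event $\{x\in\T\}$, the variable $\lambda_{\emptyset,+}$, and the variables $\kappa_y,S_y$ with $y\in(\emptyset,x]$ are $\mathcal G_x$-measurable. Given $\mathcal G_x$, on $\{x\in\T\}$, the subtree $\T_x$ has law $\bP$. By induction, for measurable $F\ge0$,
\begin{equation}\label{eq:product}
\bE\Big[\sum_{|x|=n}\ \prod_{y\in(\emptyset,x]}F(S_y)\Big]=\bE\Big[\sum_{|x|=1}F(S_x)\Big]^n .
\end{equation}

Lyons \cite{Ly} proved that the critical probability of a tree is the inverse of its branching number, and that simple random walk is transient when the branching number exceeds one. With Rayleigh monotonicity this gives the following.

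\begin{prop}[\cite{Ly}]\label{prop:lyons}
If Bernoulli percolation with some parameter $p<1$ on a locally finite tree has an infinite cluster with positive probability, then the tree is transient for any conductances bounded away from zero.
\end{prop}

\subsection{Gaussian free field}\label{sec:gff}

The Green function $g^G(x,y)$ is the expected number of visits to $y$, divided by $\lambda_y$, of the walk started at $x$ with transition probabilities $\lambda_{u,v}/\lambda_u$. Along with the field we take independent uniform variables $\omega_x\in[0,1]$, and we let $B_p=\{x:\omega_x\ge1-p\}$.

On any rooted weighted tree $T$, let $P^T_a$ be the joint law of $\omega$ and of the field defined by
\begin{equation}\label{eq:rec}
\varphi_\emptyset=a,\qquad \varphi_x=\alpha_x\varphi_{x^-}+\sigma_x\zeta_x\quad(x\ne\emptyset),
\end{equation}
where the $\zeta_x$ are independent standard Gaussians. This field is increasing in $a$. If $T$ is transient, then $g^T(\emptyset,\emptyset)=1/C_\emptyset$, and by the Markov property $P^T_a$ is $\Pg_T$ conditioned on $\varphi_\emptyset=a$; see \cite[Lemma~1.1]{AS} and \cite[Section~3]{DGP}.

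Let $\emptyset=y_0,\dots,y_k=y$ be the path to $y$, and let $a_0=a$. Multiplying the transition densities in \eqref{eq:rec}, we find that $(\varphi_{y_1},\dots,\varphi_{y_k})$ has density proportional to
\begin{equation}\label{eq:density}
\exp\Big(-\frac12\sum_{j=1}^k\big(\kappa_{y_j}(a_j-a_{j-1})^2+S_{y_j}a_{j-1}^2\big)-\frac12C_ya_k^2\Big).
\end{equation}

On trees we always consider a level $h\ge0$. We write $\emptyset\to y$ if $\varphi\ge h$ on $[\emptyset,y]$, and $\emptyset\to\infty$ if this holds for infinitely many $y$. Let $\overline\Phi$ be the standard Gaussian tail function. Since $(1-\alpha_x)/\sigma_x\le\sqrt{C_x}$,
\begin{equation}\label{eq:step}
P^T_a(\varphi_x\ge h\mid\varphi_{x^-})\ge\overline\Phi\big(h\sqrt{C_x}\big)\quad\text{on }\{\varphi_{x^-}\ge h\}.
\end{equation}
We put $\mathbb P_h=\bE[P_h^{\T}(\cdot)]$ and $\vartheta(h)=\mathbb P_h(\emptyset\to\infty)$.

\begin{deff}
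For $\eps\ge0$, a vertex $x\ne\emptyset$ is \emph{$\eps$-open} if $\varphi_x\ge h+\eps$, $\kappa_x\ge\eps$ and $\omega_x\ge\eps$. The level $h$ is \emph{robust} if for some $\eps>0$, with positive $\mathbb P_h$-probability, there is an infinite ray from the root all of whose other vertices are $\eps$-open.
\end{deff}

The following standard facts are proved in the appendix.

\begin{lemma}\label{lem:01}
On a transient weighted graph, the family $(\varphi_x,\omega_x)_x$ has a trivial tail $\sigma$-algebra. Under \eqref{eq:super} we have $\bP(C_\emptyset=0)=q$, and the following hold under $\Egw[\Pg_\T(\cdot)]$ for each $h\ge0$.
\begin{itemize}
\item[(i)] If $\vartheta(h)=0$, then a.s.\ $E^{\ge h}$ has no infinite component. If $\vartheta(h)>0$, then a.s.\ it has one, and the component of the root is infinite with positive probability.
\item[(ii)] If $h$ is robust, then for some $\eps>0$ there is a.s.\ an infinite path of $\eps$-open vertices.
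\end{itemize}
\end{lemma}

\subsection{The cable system}\label{sec:cable}

Let $D$ be a finite connected subset of an infinite weighted graph, with outer vertex boundary $\partial D$. Let $\Gamma$ be the compact metric graph in which each edge $\{x,y\}$ meeting $D$ is an interval of length $1/\lambda_{x,y}$. The cable field $\psi$ with boundary value $b$ is defined as follows. On the vertices, $\psi=b+\varphi^D$, where $\varphi^D$ is the free field with zero boundary condition outside $D$. On the edges, $\psi$ is interpolated by independent standard Brownian bridges. By the reflection principle,
\begin{equation}\label{eq:bridge}
\text{a bridge of length $1/w$ from $a>0$ to $a'>0$ stays positive with probability }1-e^{-2waa'}.
\end{equation}

Let $\cK\supset\partial D$ be compact with finitely many components. For $u$ continuous on $\Gamma$, let $\Pi_\cK u(z)$ be the expectation of $u$ at the point where Brownian motion on $\Gamma$, started at $z$, first hits $\cK$. Let $g_{\partial D}$ be the covariance of $\psi$, and let
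\[
g_\cK(z,z')=g_{\partial D}(z,z')-\Pi_\cK[g_{\partial D}(\cdot,z')](z)
\]
be the Green function killed on $\cK$. It decreases with $\cK$.

A random such set is \emph{optional} if $\{\cK\subset O\}\in\sigma(\psi|_O)$ for all open $O$. In that case $\cF_\cK$ consists of the events whose intersection with $\{\cK\subset O\}$ lies in $\sigma(\psi|_O)$ for all open $O$. The strong Markov property, see \cite[Section~3]{Lu}, states that
\begin{equation}\label{eq:markov}
\text{given $\cF_\cK$, the field $\psi$ is Gaussian with mean $\Pi_\cK\psi$ and covariance $g_\cK$.}
\end{equation}
This also holds when $\psi$ is conditioned to vanish at a fixed vertex $x\in\cK$, which amounts to adding $x$ to the boundary.

Along an increasing family of sets which is continuous in Hausdorff distance, $\Pi_\cK u$, and hence $g_\cK$, vary continuously. Indeed, $\Pi_{\cK'}u-\Pi_\cK u=\Pi_{\cK'}(u-\Pi_\cK u)$ for $\cK\subset\cK'$. Moreover $u-\Pi_\cK u$ is uniformly small near $\cK$, because Brownian motion on $\Gamma$ started close to a point is likely to hit it before moving far.

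\section{Warm up: the field at the end of an open path}\label{sec:warm}

In this section $T$ is a deterministic rooted weighted tree, $h\ge0$, $\gamma>0$, and $H=h+4\gamma^{-1/2}$. For $x\ne\emptyset$ define
\begin{equation}
\pi_x=P_h^{T\setminus T_x}(\emptyset\to x^-)>0 .
\end{equation}
This quantity does not depend on $T_x$.

\begin{lemma}\label{lem:path}
If $S_x\ge\gamma$, then
\begin{gather}
P_h^T(\emptyset\to x^-)\le\pi_x,\qquad E_h^T[\varphi_{x^-};\,\emptyset\to x^-]\le2H\pi_x,\label{eq:upper}\\
P_h^T(\emptyset\to x^-,\ \varphi_{x^-}\le H)\ge\tfrac12e^{-C_xH^2/2}\,\pi_x.\label{eq:lower}
\end{gather}
\end{lemma}

\begin{proof}
Let $y=x^-$. The case $y=\emptyset$ is trivial, so let $\emptyset=y_0,\dots,y_k=y$ with $k\ge1$. We first work under $P^0=P_h^{T\setminus T_x}$. By \eqref{eq:rec} and \eqref{eq:density}, $\varphi_y$ has mean $\mu\in[0,h]$ and variance $v\le1/S_x\le1/\gamma$. Moreover,
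\[
E^0[\varphi_y\mid\varphi_{y_0},\dots,\varphi_{y_j}]=\beta_j\varphi_{y_j}\quad\text{for some }\beta_j\in(0,1].
\]
This martingale has independent Gaussian increments. We can therefore write it as $(X_{t_j})$, where $X$ is a Brownian motion started at $\mu$ and $0=t_0<\dots<t_k=v$. Then $\{\emptyset\to y\}=\{X_{t_j}\ge\beta_jh\text{ for all }j\}$.

Let $u=2\gamma^{-1/2}$, let $\tau$ be the hitting time of $h+u$ by $X$, and let $A$ be the event that $\tau\le v$ and that $X_{t_j}\ge\beta_jh$ whenever $t_j\le\tau$. By the strong Markov property and Doob's inequality, $X^*=\sup_{s\le v}|X_{\tau+s}-X_\tau|$ satisfies $P^0(X^*>t\mid A)\le u^2/(4t^2)$. On $A\cap\{X^*\le u\}$ we have $\emptyset\to y$, so $\pi_x\ge\frac34P^0(A)$. Hence, for $t>0$,
\begin{equation}\label{eq:tail}
P^0(\emptyset\to y,\ \varphi_y>h+u+t)\le P^0(A,\ X^*>t)\le\frac{u^2}{3t^2}\,\pi_x .
\end{equation}
Since $H=h+2u$, this gives
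\[
P^0(\emptyset\to y,\ \varphi_y\le H)\ge\tfrac23\pi_x,\qquad E^0[\varphi_y;\,\emptyset\to y]\le(H+u/3)\pi_x.
\]

By \eqref{eq:density}, the law of the field on $[\emptyset,y]$ under $P_h^T$ has density $e^{-\widehat C_x\varphi_y^2/2}/E^0[e^{-\widehat C_x\varphi_y^2/2}]$ with respect to its law under $P^0$. This density is at least $e^{-C_x\varphi_y^2/2}$, which proves \eqref{eq:lower}.

It also follows that $\chi(a)=P^0(\emptyset\to y\mid\varphi_y=a)$ is the same under both laws. The function $\chi$ vanishes on $(-\infty,0)$, and it is non-decreasing because a Brownian bridge increases with its endpoint. Under $P_h^T$, the variable $\varphi_y$ has the law of $\mu/s+\zeta\sqrt{v/s}$, where $s=1+v\widehat C_x\ge1$ and $\zeta$ is standard Gaussian. Whenever this number is non-negative, it is at most $\mu+\zeta\sqrt v$. So the expectations of $\chi(\varphi_y)$ and $\varphi_y\chi(\varphi_y)$ under $P_h^T$ are at most those under $P^0$, which proves \eqref{eq:upper}.
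\end{proof}

\section{A finite-size criterion}\label{sec:crit}

Fix $h\ge0$ and $K>0$. For $x\in\T\setminus\{\emptyset\}$, consider the $P_h^\T$-probability that all vertices of $(\emptyset,x]$ are $\eps$-open. By \eqref{eq:density}, it depends on $\T_x$ only through $C_x$, and continuously so. Let $r_x(\eps)$ be its minimum over all values $C_x\in[0,K]$. Then $r_x(\eps)$ is $\mathcal G_x$-measurable, and $r_x(\eps)\uparrow r_x(0)$ as $\eps\downarrow0$ by Dini's theorem.

\begin{prop}\label{prop:crit}
Let $L\subset\T\setminus\{\emptyset\}$ be a random set in which no vertex is an ancestor of another. Suppose that $\{x\in L\}\in\mathcal G_x$ for all $x$, that $\lambda_{\emptyset,+}\le K$ whenever $L$ is non-empty, and that
\[
\bE\Big[\sum_{x\in L}r_x(0)\Big]>1 .
\]
Then $h$ is robust.
\end{prop}

\begin{proof}
By monotone convergence, we may intersect $L$ with a deterministic set of $n<\infty$ labels and choose $\eps>0$ in such a way that $\beta:=\bE[\sum_{x\in L}r_x(\eps)]>1$. Let $\xi_x$ be the indicator that all vertices of $(\emptyset,x]$ are $\eps$-open, with $\xi_\emptyset=1$. Set
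\[
s_k(T)=\ind_{\{C_\emptyset\le K\}}\,P_h^T(\xi_x=1\text{ for some $x$ with }|x|=k),\qquad p_k=\bE[s_k(\T)].
\]
The sequence $(p_k)$ is non-increasing, and $p_0>0$.

Condition on the tree, and on $(\varphi,\omega)$ at all vertices which are not strict descendants of a vertex of $L$. The configurations below the vertices of $L$ are then independent. If $\xi_x=1$, then $\varphi_x\ge h$, so by monotonicity the $\eps$-open path to $x$ extends for $k$ more generations with probability at least $s_k(\T_x)$. Since $C_\emptyset\le K$ when $L$ is non-empty,
\[
s_{k+1}(\T)\ge E_h^\T\Big[1-\prod_{x\in L}\big(1-\xi_xs_k(\T_x)\big)\Big].
\]
The expression in brackets is at least $n^{-1}\sum_{x\in L}\xi_xs_k(\T_x)$, and it is also at least
\[
\sum_{x\in L}\xi_xs_k(\T_x)-\sum_{x\ne x'\in L}s_k(\T_x)s_k(\T_{x'}).
\]
If $s_k(\T_x)>0$, then $C_x\le K$, and so $E_h^\T[\xi_x]\ge r_x(\eps)$. Conditioning on $\mathcal G_x$ shows that the first sum has mean at least $\beta p_k$. If neither of two labels is an ancestor of the other, then given that both belong to $\T$, their subtrees are independent with law $\bP$. So the second sum has mean at most $n^2p_k^2$. We obtain
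\[
p_{k+1}\ge\beta p_k/n\qquad\text{and}\qquad p_k\ge p_{k+1}\ge\beta p_k-n^2p_k^2 .
\]
The first inequality gives $p_k>0$ for all $k$. The second then gives $p_k\ge(\beta-1)/n^2$. Letting $k\to\infty$ and using K\"onig's lemma, we conclude that $h$ is robust.
\end{proof}

\section{Percolation of the level set}\label{sec:perc}

The aim of this section is the following statement. Constants $c,c'>0$ may depend on $\nu$, $h$, $\gamma$ and $K$.

\begin{prop}\label{prop:robust}
The level $0$ is robust, and so is every level $h\ge0$ with $\vartheta(h)>0$.
\end{prop}

Let $\rho(t)=\bE[\sum_{|x|=1}e^{-tS_x}]$. At most one child of the root has $S_x<C_\emptyset/2$, so
\[
Ne^{-tC_\emptyset}\le\sum_{|x|=1}e^{-tS_x}\le1+Ne^{-tC_\emptyset/2}.
\]
Also $\bE[N;\T\text{ finite}]=qf'(q)<\infty$. Hence \eqref{eq:finite} holds if and only if $\rho(t)<\infty$ for some $t>0$. In that case, dominated convergence and $\bP(C_\emptyset=0)=q$ give
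\begin{equation}\label{eq:rho}
\lim_{t\to\infty}\rho(t)=\bE\big[\#\{x:|x|=1,\ S_x=0\}\big]=f'(q)<1 .
\end{equation}
We write $\Omega_K=\{\lambda_{\emptyset,+}\le K\}$.

\begin{lemma}\label{lem:finite}
If \eqref{eq:finite} fails, then every $h\ge0$ is robust. If \eqref{eq:finite} holds, then $\vartheta(h)=0$ for all large $h$.
\end{lemma}

\begin{proof}
Suppose that $\rho\equiv\infty$. Choose $K$ with $\bP(\Omega_K,N\ge1)>0$. On this event let $L$ be the set of children of the vertex $1$, and let $L$ be empty otherwise. If $x\in L$ and $C_x\le K$, then $C_1\le S_x+K$. By \eqref{eq:step},
\[
r_x(0)\ge\overline\Phi\big(h\sqrt{S_x+K}\big)\,\overline\Phi\big(h\sqrt K\big)\ge c\,e^{-(1+h^2)S_x}.
\]
Thus $\bE[\sum_{x\in L}r_x(0)]\ge c\,\bP(\Omega_K,N\ge1)\,\rho(1+h^2)=\infty$, and Proposition~\ref{prop:crit} applies.

Now assume \eqref{eq:finite}. On a transient tree, let $e$ be the equilibrium measure of $[\emptyset,x]$. Its total mass is $|e|=C_x+\sum_{y\in(\emptyset,x]}S_y$, and $\sum_ye(y)\varphi_y$ is a centered Gaussian of variance $|e|$. Therefore
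\[
\Pg_\T(\emptyset\to x)\le\exp(-h^2|e|/2)\le\prod_{y\in(\emptyset,x]}\exp(-h^2S_y/2).
\]
By \eqref{eq:product}, the component of the root is a.s.\ finite once $\rho(h^2/2)<1$. We conclude by \eqref{eq:rho} and Lemma~\ref{lem:01}(i).
\end{proof}

In the next three lemmas we assume \eqref{eq:finite}. Choose $t$ with $\rho(t)<1$, and then $\gamma>0$ with $e^{t\gamma}\rho(t)<1$. A vertex $x\ne\emptyset$ is a \emph{gate} if $S_x\ge\gamma$. By \eqref{eq:product}, the expected number of $x$ in generation $k$ with no gate in $(\emptyset,x]$ is at most $(e^{t\gamma}\rho(t))^k$. Applying this to every subtree, we see that a.s.\ every infinite ray contains infinitely many gates.

For $n\ge1$, let $\T_{<n}$ be the set of $y$ such that $(\emptyset,y]$ contains fewer than $n$ gates. It is a.s.\ finite by K\"onig's lemma, and it increases to $\T$. Its outer boundary $L_n$ consists of the gates $x$ such that $(\emptyset,x]$ contains exactly $n$ gates. Both $\{x\in L_n\}$ and $\pi_x$ are $\mathcal G_x$-measurable. Put
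\begin{equation}
Z_n(K)=\bE\Big[\ind_{\Omega_K}\sum_{x\in L_n}\pi_x\Big].
\end{equation}

\begin{lemma}\label{lem:Z}
If $\sup_nZ_n(K)=\infty$ for some $K$, then $h$ is robust.
\end{lemma}

\begin{proof}
By \eqref{eq:lower} and \eqref{eq:step}, every gate satisfies $r_x(0)\ge\frac12e^{-KH^2/2}\,\overline\Phi(h\sqrt K)\,\pi_x$. For a suitable $n$, apply Proposition~\ref{prop:crit} with $L=L_n$ on $\Omega_K$ and $L$ empty otherwise.
\end{proof}

\begin{lemma}\label{lem:survive}
If $\vartheta(h)>0$, then $\sup_nZ_n(K)=\infty$ for some $K$.
\end{lemma}

\begin{proof}
Choose $K$ with $\mathbb P_h(\Omega_K,\emptyset\to\infty)>0$, and suppose that $Z:=\sup_nZ_n(K)<\infty$. Let $\mathcal H_n$ be generated by the weighted tree and by the field on $\T_{<n}$, and let $R_n=\{x\in L_n:\emptyset\to x^-\}$. The function
\[
d(T,a)=P_a^T(\varphi_y<h\text{ for all $y$ with }|y|=1)
\]
is positive and non-increasing in $a$. If $x\in R_n$, then $\varphi_{x^-}\ge0$, so by \eqref{eq:rec} we have $\varphi_x\le\varphi_{x^-}$ with conditional probability at least $1/2$. Hence
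\begin{equation}\label{eq:die}
\mathbb P_h(\emptyset\not\to\infty\mid\mathcal H_n)\ge\prod_{x\in R_n}\tfrac12\,d(\T_x,\varphi_{x^-}).
\end{equation}

Fix $a>0$ and $s\in(0,1)$. Let $A_n$ be the event that $|R_n|>a$, or that some $x\in R_n$ has $\varphi_{x^-}>a$ or $d(\T_x,a)<s$. By \eqref{eq:upper}, Markov's inequality and the independence of $\T_x$ and $\mathcal G_x$,
\begin{equation}\label{eq:An}
\mathbb P_h(\Omega_K\cap A_n)\le Z\Big(\frac{1+2H}{a}+\bP\big(d(\T,a)<s\big)\Big).
\end{equation}
Outside $A_n$, the right-hand side of \eqref{eq:die} is at least $(s/2)^a$. By L\'evy's zero--one law, the left-hand side tends to zero a.s.\ on $\{\emptyset\to\infty\}$. So on this event $A_n$ occurs for all large $n$. By Fatou's lemma, $\mathbb P_h(\Omega_K,\emptyset\to\infty)$ is at most the right-hand side of \eqref{eq:An}. Letting $s\to0$ and then $a\to\infty$ gives a contradiction.
\end{proof}

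\begin{lemma}\label{lem:zero}
If $m<\infty$ and $h=0$, then $\sup_nZ_n(K)=\infty$ for some $K$.
\end{lemma}

\begin{proof}
We first show that $\bE[C_\emptyset]<\infty$, whatever the tails of the conductances. Since $m<\infty$, there is $a$ with $\mathbb E^\nu[\#\{i:\lambda_i>a\}]\le1/2$. From $\widehat C_x\le\kappa_x\wedge C_x$ we get, for all $s>0$,
\[
C_\emptyset\wedge s\le aN+\sum_{|x|=1}\ind_{\{\kappa_x>a\}}(C_x\wedge s).
\]
Taking expectations gives $\bE[C_\emptyset\wedge s]\le2am$, and hence $\bE[C_\emptyset]\le2am$.

For $y\ne\emptyset$ define
\[
J_y=\widehat C_y\,E_0^\T[\varphi_{y^-};\,\emptyset\to y^-],\qquad
\Delta_y=C_y\,E_0^\T[\max(-\varphi_y,0);\,\emptyset\to y^-]\ge0 .
\]
By \eqref{eq:rec}, $J_y=C_yE_0^\T[\varphi_y;\emptyset\to y^-]$. On the other hand, $\sum_{z^-=y}J_z=C_yE_0^\T[\max(\varphi_y,0);\emptyset\to y^-]$. Thus $\sum_{z^-=y}J_z=J_y+\Delta_y$: the function $J$ is a flow with sources $\Delta$. It vanishes in generation one. Summing over the finite set $\T_{<n}\setminus\{\emptyset\}$ and using \eqref{eq:upper},
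\begin{equation}\label{eq:flow}
\sum_{y\in\T_{<n}\setminus\{\emptyset\}}\Delta_y=\sum_{x\in L_n}J_x\le2H\sum_{x\in L_n}C_x\pi_x .
\end{equation}

We now bound the sources from below. The event
\[
A_x=\{x1\in\T,\ \lambda_{x,+}\le K,\ \kappa_{x1}\ge1/K,\ 1/K\le C_{x1}\le K\}
\]
depends only on $\T_x$. Fix $K$ with $\bP(A_\emptyset)>0$. On $A_x$ we have $1/(2K)\le C_x\le K$, $\sigma_x\le\sqrt{2K}$ and $\sigma_{x1}\ge1/\sqrt{2K}$.

Let $x$ be a gate for which $A_x$ holds. By \eqref{eq:lower}, the event
\[
\big\{\emptyset\to x^-,\ \ \varphi_{x^-}\le H,\ \ 0\le\zeta_x\le1,\ \ \zeta_{x1}\le-\sqrt{2K}\,(H+\sqrt{2K}+1)\big\}
\]
has $P_0^\T$-probability at least $c\pi_x$. On this event $0\le\varphi_x\le H+\sqrt{2K}$ and $\varphi_{x1}\le-1$. Hence $\Delta_{x1}\ge c\pi_x/K$.

If $x\in L_k$ with $k\le n$ and $A_x$ holds, then $x1\in\T_{<n+2}$. Apply \eqref{eq:flow} with $n+2$ in place of $n$, multiply by $\ind_{\Omega_K}$, and take expectations, conditioning each term on $\mathcal G_x$. Since $\bE[C_\emptyset]<\infty$ and $\bP(A_\emptyset)>0$, we obtain
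\[
Z_{n+2}(K)\ge c'\sum_{k=1}^nZ_k(K)\qquad\text{for all }n\ge1 .
\]
On $A_\emptyset\subset\Omega_K$ the tree is infinite, so $L_1$ is non-empty and $Z_1(K)>0$. The last display shows first that $Z_n(K)\ge c'Z_1(K)$ for $n\ge3$, and then that $Z_n(K)\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:robust}]
By Lemma~\ref{lem:finite} we may assume \eqref{eq:finite}. Lemmas~\ref{lem:Z} and \ref{lem:survive} show that $h$ is robust when $\vartheta(h)>0$. If $m<\infty$, then $0$ is robust by Lemmas~\ref{lem:Z} and \ref{lem:zero}. If $m=\infty$, we argue as in \cite[Section~3]{DGP}. The vertices $x$ with $\zeta_y\ge0$ for all $y\in(\emptyset,x]$ form a supercritical Galton--Watson tree, on which $\varphi\ge0$ by \eqref{eq:rec}. So $\vartheta(0)>0$, and $0$ is again robust.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gw} and of Theorem~\ref{thm:phase}(i)]
By Lemma~\ref{lem:01}(ii), if $h$ is robust then $h_*(\T)\ge h+\eps$ a.s.\ for some $\eps>0$. Proposition~\ref{prop:robust} thus gives $h_*(\T)>0$. Applying Lemma~\ref{lem:01}(i) to all rational $h\ge0$ shows that $h_*(\T)$ is a.s.\ a constant $h_*$, and that $E^{\ge h}$ a.s.\ percolates for $h<h_*$. Lemma~\ref{lem:finite} gives the criterion for $h_*<\infty$.

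Finally, if $h_*<\infty$, then $h_*$ cannot be robust. So $\vartheta(h_*)=0$ by Proposition~\ref{prop:robust}, and a.s.\ $E^{\ge h_*}$ has no infinite component.
\end{proof}

\section{Transience of the level sets}\label{sec:trans}

\begin{proof}[Proof of Theorem~\ref{thm:phase}(ii)]
By Rayleigh monotonicity we may assume $0\le h<h_*$. Then $\vartheta(h)>0$, so $h$ is robust. Take $\eps\in(0,1)$ from Lemma~\ref{lem:01}(ii), and let $p=\sqrt{1-\eps}$. Let $\mathfrak F$ be the forest induced by the vertices $x\in E^{\ge h}\cap B_p$, $x\ne\emptyset$, with $\kappa_x\ge\eps$.

The intersection of two independent copies of $B_p$ has the law of $B_{1-\eps}$. Hence an independent Bernoulli percolation of parameter $p$ on $\mathfrak F$ a.s.\ has an infinite cluster. By Fubini's theorem, a.s.\ one of the countably many components of $\mathfrak F$ satisfies the hypothesis of Proposition~\ref{prop:lyons}. All its edges have conductance at least $\eps$, so it is transient both for $\lambda$ and for unit conductances. The same is then true of the component of $E^{\ge h}\cap B_p$ containing it.
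\end{proof}

\section{Percolation on graphs with bounded weights}\label{sec:graph}

In this section we prove Theorem~\ref{thm:graph}. Dividing the conductances by $2\Lambda$ multiplies the field by $\sqrt{2\Lambda}$. We may therefore assume that $\lambda_x\le1/2$ for all $x$, and we set
\[
\delta=\tfrac1{10},\qquad\eta=\tfrac12 .
\]
Fix $h\in[0,\delta)$ and a finite connected set $D\ni o$. Let $\psi$ be the cable field on $\Gamma$ from Section~\ref{sec:cable}, with boundary value $b=\delta-h\in(0,\delta]$.

The \emph{star} of $x\in D$ is the union of the half-edges issued from $x$, including $x$ and excluding the midpoints of the edges. Distinct stars are disjoint. For $I\subset D$ define
\[
\ell_I(z)=\begin{cases}\delta&\text{if }z\in I,\\ -\eta&\text{if $z\notin I$ lies in the star of a vertex of }I,\\ 0&\text{otherwise,}\end{cases}
\qquad O_I=\{z\in\Gamma:\psi_z>\ell_I(z)\}.
\]
The function $\ell_I$ is upper semicontinuous, so $O_I$ is open. Let $\theta(I)$ be the probability that a path in $O_I$ joins $o$ to $\partial D$. We will show that $\theta$ is increasing. The gain and the loss from adding a vertex to $I$ will be bounded in terms of
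\begin{equation}
\Psi_+(s)=(1-e^{-2\eta s})\int_\delta^\infty e^{-a(s+\eta)-a^2/2}\,da,\qquad \Psi_-(s)=\delta e^{\delta^2}\sinh(\delta s),\qquad s\ge0 .
\end{equation}
We have $\Psi_+(s)\ge\Psi_-(s)$ unless $s$ is large. The next lemma handles large values by a stopping argument like the one leading to \eqref{eq:tail}.

\begin{lemma}\label{lem:mart}
Let $(M_t)_{t\ge0}$ be a continuous $(\cF_t)$-martingale with $M_0\le\delta$ and $\langle M\rangle_\infty\le1$. Let $V\ge0$ satisfy $M_\infty-\delta\le V\le M_\infty+\eta$. Then $E[\Psi_+(V)-\Psi_-(V)\mid\cF_0]\ge0$.
\end{lemma}

\begin{proof}
For $s\ge0$ we have $1-e^{-s}\ge s/(1+s)$, as well as the Mills ratio bound $\int_0^\infty e^{-as-a^2/2}da\ge1/(1+s)$. Hence, for $s\in[0,4]$,
\[
\Psi_+(s)\ge\frac{s\,e^{-0.1s-0.055}}{(1+s)(1.6+s)}\ge\frac{0.63\,s}{(1+s)(1.6+s)} .
\]
The denominator is at most $28$ on $[0,4]$, and at most $7s$ on $[0.4,4]$. Also $\Psi_-(s)\le0.102\sinh(s/10)$ for all $s\ge0$, and this is at most $0.011s$ on $[0,4]$. Therefore
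\begin{equation}\label{eq:num}
\Psi_+\ge\Psi_-\ \text{ on }[0,4],\qquad\Psi_+\ge0.09\ \text{ on }[0.4,4].
\end{equation}

Let $\tau=\inf\{t:M_t=2\}$. On $\{\tau=\infty\}$ we have $V\le2.5$, so $\Psi_+(V)\ge\Psi_-(V)$.

On $\{\tau<\infty\}$, let $\xi=M_\infty-2$. Given $\cF_\tau$, this variable is centered and has variance at most $1$. The exponential martingale gives $E[e^{\xi/10}\mid\cF_\tau]\le e^{0.005}$, and Jensen's inequality gives $E[e^{-\xi/10}\mid\cF_\tau]\ge1$. If $|\xi|\le3/2$, then $V\in[0.4,4]$. So by Chebyshev's inequality and \eqref{eq:num},
\[
E[\Psi_+(V)\mid\cF_\tau]\ge\tfrac59\cdot0.09=0.05 .
\]
Since $V\le2.5+\xi$,
\[
E[\Psi_-(V)\mid\cF_\tau]\le0.102\,E[\sinh(0.25+\xi/10)\mid\cF_\tau]\le0.051\,(e^{0.255}-e^{-0.25})<0.03 .
\]
Combining the two cases proves the lemma.
\end{proof}

\begin{prop}\label{prop:mono}
For all $I\subset D$ and $x\in D\setminus I$, we have $\theta(I\cup\{x\})\ge\theta(I)$.
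\end{prop}

\begin{proof}
\emph{Step 1: integrating over the star.} Let $\Gamma'$ be the complement in $\Gamma$ of the star of $x$, and let $\cM\subset\Gamma'$ be the set of midpoints of the edges at $x$. If $z$ is the midpoint of $\{x,y\}$, the half-edge from $x$ to $z$ has conductance $w_z=2\lambda_{x,y}$. Put
\[
W=\sum_{z\in\cM}w_z\le1,\qquad Y=\sum_{z\in\cM}w_z\psi_z .
\]
Let $Q$ be the law of $\psi$ conditioned on $\psi_x=0$. Given $\psi|_{\Gamma'}$, the variable $\psi_x$ is Gaussian with mean $Y/W$ and variance $1/W$. So for some constant $c_0>0$, the joint law of $(\psi_x,\psi|_{\Gamma'})$ is
\begin{equation}\label{eq:joint}
c_0\,e^{aY-Wa^2/2}\,da\,dQ .
\end{equation}

The sets $O_I$ and $O_{I\cup\{x\}}$ have the same intersection $O'$ with $\Gamma'$, and $\partial D\subset O'$. Let $\cA$ be the component of $o$ in $O'$, taken empty if $o\notin O'$. Let $\cB$ be the union of the components of $O'$ which meet $\partial D$. Define
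\[
\mathcal N=\{\cA\cap\partial D=\varnothing,\ o\in\cA\cup\{x\}\},\qquad U=\sum_{z\in\cM\cap\cA}w_z\psi_z,\qquad V=\sum_{z\in\cM\cap\cB}w_z\psi_z .
\]
All terms of these sums are positive, since $\ell_I$ vanishes at midpoints. Outside $\mathcal N$, the connection from $o$ to $\partial D$ occurs in both $O_I$ and $O_{I\cup\{x\}}$, or in neither. On $\mathcal N$, the sets $\cA$ and $\cB$ are disjoint.

Suppose first that $x\ne o$. On $\mathcal N$, the connection occurs exactly when $x$ is joined by open half-edges to both $\cM\cap\cA$ and $\cM\cap\cB$. By \eqref{eq:bridge}, given $\psi|_{\Gamma'}$ and $\psi_x=a$, its probability is
\begin{align*}
&\text{equal to}&&\ind_{\{a>0\}}(1-e^{-2aU})(1-e^{-2aV})&&\text{for }O_I,\\
&\text{at least}&&\ind_{\{a>\delta\}}(1-e^{-2aU})(1-e^{-2(a+\eta)V})&&\text{for }O_{I\cup\{x\}}.
\end{align*}
If $x=o$, then $U=0$, and the same holds with the factor $1-e^{-2aU}$ omitted.

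Let $F(a)=e^{aU}(1-e^{-2aU})=2\sinh(aU)$ if $x\ne o$, and $F(a)=1$ if $x=o$. In both cases $F$ is non-negative and non-decreasing on $[0,\infty)$. Put $Y'=Y-U$. We integrate against \eqref{eq:joint}, using $F(a)\ge F(\delta)$ for $a>\delta$ and $F(a)\le F(\delta)$ for $a\le\delta$. This gives
\begin{equation}\label{eq:diff}
\theta(I\cup\{x\})-\theta(I)\ge c_0\,E_Q\big[\ind_{\mathcal N}F(\delta)\,(\Xi_+-\Xi_-)\big],
\end{equation}
where
\[
\Xi_+=(1-e^{-2\eta V})\int_\delta^\infty e^{-2aV}e^{aY'-Wa^2/2}\,da,\qquad
\Xi_-=\int_0^\delta(1-e^{-2aV})\,e^{aY'-Wa^2/2}\,da .
\]

\emph{Step 2: exploring the two clusters.} From now on we work under $Q$. Let $\cB_t$ be the set of points joined to $\partial D$ by a path in $O'$ of length at most $t$, and let
\[
\cK_t=\{o,x\}\cup\overline\cA\cup\overline{\cB_t},\qquad\cF_t=\cF_{\cK_t},\qquad t\in[0,\infty].
\]
These sets are optional and have finitely many components. They increase continuously in Hausdorff distance, and they are constant once $t$ exceeds the total length of $\Gamma$. The event $\mathcal N$, the set $\cM\cap\cA$ and the variable $F(\delta)$ are $\cF_0$-measurable, while $V$ is $\cF_\infty$-measurable. By \eqref{eq:markov}, given $\cF_t$, the variable $Y'$ is Gaussian with mean and variance
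\[
M_t=\sum_{z\in\cM\setminus\cA}w_z\,\Pi_{\cK_t}\psi(z),\qquad
v_t=\sum_{z,z'\in\cM\setminus\cA}w_zw_{z'}\,g_{\cK_t}(z,z').
\]
Both are continuous in $t$, and $v_t$ is non-increasing. Since $M_t=E_Q[Y'\mid\cF_t]$ and $M_t^2+v_t=E_Q[(Y')^2\mid\cF_t]$ are martingales, $\langle M\rangle_t=v_0-v_t$.

The variance $v_0$ is the supremum of $(\sum_{z\in\cM\setminus\cA}w_zu(z))^2$ over the functions $u$ which vanish on $\cK_0$ and satisfy $\int_\Gamma(u')^2\le1$. Such a function vanishes at $x$, so $\sum_{z\in\cM}w_zu(z)^2\le1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:var}
0\le v_\infty\le v_0\le W\le1 .
\end{equation}

We claim that on $\mathcal N$,
\begin{equation}\label{eq:means}
M_0\le\delta\qquad\text{and}\qquad r:=M_\infty-V\in[-\eta,\delta].
\end{equation}
A point of $\overline\cA\setminus\cA$ or of $\overline\cB\setminus\cB$ lies in the closure of $O'$ but not in $O'$. So the value of $\psi$ there belongs to $[-\eta,\delta]$. The same is true at $x$, where $\psi=0$, and on $\partial D$, where $\psi=b$.

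Now consider Brownian motion started at $z\in\cM\setminus\cA$. It cannot first hit $\cK_0$ at a point of $\cA$. Indeed, $\cA$ is open in $\Gamma'$, so the motion would have to arrive along a half-edge from $x$ to a point of $\cM\cap\cA$, and it would then have visited $x$ before. Thus $\Pi_{\cK_0}\psi(z)\le\delta$, and $M_0\le\delta W\le\delta$. For the same reason, Brownian motion started at $z\in\cM\setminus(\cA\cup\cB)$ does not first hit $\cK_\infty$ in $\cA\cup\cB$, so $\Pi_{\cK_\infty}\psi(z)\in[-\eta,\delta]$. The terms with $z\in\cM\cap\cB$ contribute exactly $V$ to $M_\infty$. Since $W\le1$, this proves \eqref{eq:means}.

\emph{Step 3: comparing gain and loss.} We have $E_Q[e^{aY'}\mid\cF_\infty]=e^{a(V+r)+v_\infty a^2/2}$. By \eqref{eq:var} and \eqref{eq:means}, on $\mathcal N$,
\begin{align*}
E_Q[\Xi_+\mid\cF_\infty]&=(1-e^{-2\eta V})\int_\delta^\infty e^{-aV+ar-(W-v_\infty)a^2/2}\,da\ \ge\ \Psi_+(V),\\
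E_Q[\Xi_-\mid\cF_\infty]&=\int_0^\delta2\sinh(aV)\,e^{ar-(W-v_\infty)a^2/2}\,da\ \le\ \Psi_-(V).
\end{align*}
In the last bound we used $\sinh(aV)\le(a/\delta)\sinh(\delta V)$ for $0\le a\le\delta$. Lemma~\ref{lem:mart}, applied to $\ind_{\mathcal N}M_t$ and $\ind_{\mathcal N}V$, now gives $E_Q[\Xi_+-\Xi_-\mid\cF_0]\ge0$ on $\mathcal N$. Since $\ind_{\mathcal N}F(\delta)$ is non-negative and $\cF_0$-measurable, the right-hand side of \eqref{eq:diff} is non-negative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
The value of $\theta(\varnothing)$ is known, see \cite{LW,DW}, and we recall the argument. Apply \eqref{eq:markov} to the closure of the union of the components of $\{\psi>0\}$ which meet $\partial D$. If $o$ is not in this union, then $\psi_o$ is conditionally a centered Gaussian. Hence
\[
\theta(\varnothing)=E[\operatorname{sign}\psi_o]=P(|\varphi^D_o|<b)\ge\Pg_G(|\varphi_o|<b),
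\]
where the inequality holds because $\varphi^D_o$ has smaller variance than $\varphi_o$. By Proposition~\ref{prop:mono}, $\theta(D)\ge\theta(\varnothing)$.

Every vertex of $D\cap O_D$ satisfies $\varphi^D>\delta-b=h$. Fix a finite set $D_0\ni o$, and let $D\supset D_0$. With probability at least $\theta(D)$, there is then a path in $D_0\cap\{\varphi^D\ge h\}$ from $o$ to a vertex having a neighbor outside $D_0$. This is a closed condition on finitely many coordinates, and $\varphi^D$ converges in law to $\varphi$ as $D\uparrow G$. So the same event for $\varphi$ has probability at least $\Pg_G(|\varphi_o|<\delta-h)$. Letting $D_0\uparrow G$ gives \eqref{eq:theta}. The existence of an infinite component is a tail event, so it has probability one by Lemma~\ref{lem:01}.
\end{proof}

\section*{Appendix: Zero--one laws}

The arguments below are standard; compare \cite[Lemma~5.1]{AS} and \cite[Appendix]{DGP}.

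\begin{proof}[Proof of Lemma~\ref{lem:01}]
Let $D_n\uparrow G$ be finite sets. Given the variables outside $D_n$, the field is the sum of an independent copy of $\varphi^{D_n}$ and of a harmonic extension. The variance of the latter at $x$ is $g^G(x,x)-\operatorname{Var}\varphi^{D_n}_x$, which tends to zero. So for a bounded Lipschitz function of finitely many $(\varphi_x,\omega_x)$, the conditional expectation given the outside of $D_n$ converges in $L^1$ to the expectation. Tail events are thus independent of all such functions, and hence trivial.

Next, let $\mathcal P$ be a measurable set of infinite weighted trees with $\bP(\mathcal P)>0$. The probability $s$ that no subtree $\T_x$ belongs to $\mathcal P$ satisfies $s<1$ and $s\le f(s)$, so $s\le q$. Consequently,
\begin{equation}\tag{A.1}\label{eq:sub}
\Pgw\text{-a.s., there is $x$ with }\T_x\in\mathcal P .
\end{equation}
For small $c>0$ and $p<1$ close to one, keeping each edge of conductance at least $c$ with probability $p$ yields a supercritical Galton--Watson tree. By Proposition~\ref{prop:lyons}, $\T$ is transient with positive probability. By \eqref{eq:sub} it is $\Pgw$-a.s.\ transient, that is, $\bP(C_\emptyset=0)=q$.

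Now fix $\eps\ge0$. Let $\mathcal P$ be the set of trees $T$ which, with positive $P_h^T$-probability, have a ray from the root whose other vertices are $\eps$-open. Suppose that $\bP(\mathcal P)>0$, and take $x$ as in \eqref{eq:sub}. Since $\Pg_\T(\varphi_x\ge h)>0$, the recursion \eqref{eq:rec} and monotonicity show that an infinite $\eps$-open path exists with positive $\Pg_\T$-probability. By tail triviality it exists a.s. This proves (ii). With $\eps=0$ it proves the second part of (i), where for the claim about the root we take $x=\emptyset$ on the event $\{\T\in\mathcal P\}$.

Finally, suppose that $\vartheta(h)=0$. Then a.s., for every $x$, the event that the root of $\T_x$ is connected to infinity has $P_h^{\T_x}$-probability zero. The laws of $(\varphi_y)_{y\ne\emptyset}$ under $P^T_a$, $a\in\R$, are mutually absolutely continuous, because the root has finitely many children. So a.s.\ no vertex is the start of a descending ray in $E^{\ge h}$, and all components of $E^{\ge h}$ are finite.
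\end{proof}

\end{document}
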